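\documentclass[11pt]{amsart}
\usepackage{amssymb,cite,hyperref}
\usepackage[headings]{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\jet}{\mathbf j}
\newcommand{\fb}{\mathfrak b}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[The Euler--Korteweg system with a vacuum free boundary]{Local well-posedness for the Euler--Korteweg system with a vacuum free boundary}
\author{Claude}
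\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Euler--Korteweg system on $\R^d$ for compactly supported densities, so that the capillary dispersion degenerates along a moving boundary. Under the capillary analogue of the physical vacuum condition, we prove local well-posedness in weighted Sobolev spaces, in every dimension and for large data with vorticity. For constant capillarity this is the problem of an inviscid drop with zero contact angle. We then show that the solutions are unique and stable among all dissipative weak solutions with bounded density.
\end{abstract}

\maketitle

\section{Introduction}

We study an inviscid capillary fluid in $\R^d$, $d\geq1$, whose density $\rho\geq 0$ and velocity $u$ evolve by the Euler--Korteweg system
\begin{equation}\label{EK}\tag{EK}
\begin{cases}
\rho_t+\dv(\rho u)=0,\smallskip\\
\rho\bigl(u_t+u\cdot\nabla u+\nabla g(\rho)\bigr)=\rho\nabla\bigl(K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2\bigr),\smallskip\\
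(\rho,u)(0)=(\rho_0,u_0).
\end{cases}
\end{equation}
The capillarity $K>0$ and the enthalpy $g$ are smooth functions on $(0,\infty)$. The choice $K=1$, $g=\rho$ gives the shallow water equations with surface tension.

The system is Hamiltonian, with energy
\[
H:=\int\tfrac12\rho|u|^2+\tfrac12K(\rho)|\nabla\rho|^2+Q(\rho)\,dx,\qquad Q(\rho):=\int_0^\rho g(s)\,ds.
\]
The mass $\int\rho\,dx$ and the momentum $\int\rho u\,dx$ are further formal invariants.

Our subject is the Cauchy problem when $\rho_0$ has compact support. To see the difficulty, set
\[
\ell=\ell(\rho):=\int_0^\rho\sqrt{K(s)/s}\,ds,\qquad a:=\sqrt{\rho K(\rho)},\qquad w:=\nabla\ell=a\nabla\log\rho,\qquad z:=u+iw.
\]
Then \eqref{EK} implies the quasilinear Schr\"odinger equation
\[
i(z_t+u\cdot\nabla z)=\nabla(a\dv z)+\text{terms of order at most one}.
\]
When the density is bounded below, Benzoni-Gavage, Danchin and Descombes~\cite{BDD} used this equation to prove local well-posedness. See also~\cite{BMM} for the torus and~\cite{AH} for small global solutions. For the quantum capillarity $K=c/\rho$ the coefficient $a$ is constant, and weak solutions with vacuum come from the nonlinear Schr\"odinger equation~\cite{AM}. For constant capillarity, however, and for every power $K=\rho^\mu$ with $\mu>-1$, the coefficient $a$ vanishes at the edge of the fluid. Generalized solutions that allow vacuum are available, for instance by convex integration~\cite{DFM} or in the energy-variational sense~\cite{ELS}, but these constructions give neither uniqueness nor regularity of the edge.

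We assume throughout that $\ell(\rho)$ is finite, and that there are functions $a,G$, smooth on $[0,\ell(\infty))$ up to the left endpoint, and a number $\sigma>0$ such that
\begin{equation}\label{Hyp}
\sqrt{\rho K(\rho)}=a(\ell),\qquad g(\rho)=G(\ell),\qquad a(0)=0,\qquad a'(0)=\tfrac1\sigma.
\end{equation}
For $K=\rho^\mu$ with $\mu>-1$ we have $\sigma=\frac2{\mu+1}$ and $a=\ell/\sigma$. For $K=1$ we have $\ell=2\sqrt\rho$, so $g$ may be any smooth function of $\sqrt\rho$. The pressure need not be monotone.

The fluid initially fills a bounded open set $\Omega_0$, and meets the vacuum at the rate
\begin{equation}\label{Rate}
\ell(\rho_0(x))\approx\dist(x,\partial\Omega_0).
\end{equation}
At this rate the capillary acceleration is bounded, and in general non-zero, on the boundary. Thus \eqref{Rate} is the analogue of the physical vacuum condition for the compressible Euler equations, where well-posedness is due to Coutand and Shkoller~\cite{CS} and Jang and Masmoudi~\cite{JM}; see also Ifrim and Tataru~\cite{IT}. For $K=1$, it says that $\rho_0\approx\dist^2$, which describes a drop with zero contact angle.

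Degenerate dispersion has mostly been studied through one-dimensional models. Germain, Harrop-Griffiths and Marzuola~\cite{GHM} proved existence and uniqueness for a degenerate KdV equation. Harrop-Griffiths and Marzuola~\cite{HM} treated a Schr\"odinger equation whose dispersion coefficient vanishes at least quadratically, for data that are analytic in a flattened variable. In both works the support is fixed, and bicharacteristics never reach its edge. Under \eqref{Rate} the coefficient $a$ vanishes only linearly and bicharacteristics arrive in finite time. This is the range in which~\cite{HM} expects ill-posedness for its model. Jeong and Oh~\cite{JO} have proved that such models are ill-posed in unweighted spaces.

For the shallow water system with surface tension, Li, Liu and Peschka~\cite{LLP} solved the one-dimensional problem with viscosity and a positive contact angle. There is also a recent preprint of Liu and Yang~\cite{LY} on local well-posedness for the inviscid shallow water equations with surface tension. Its full text was not available to us, and we claim no priority for any special case it may cover.

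Our main result solves the free boundary problem for \eqref{EK} under \eqref{Rate}. The weighted Sobolev spaces $X^N$, the data set $S^N$ and the class of dissipative solutions are defined in Section~\ref{sect:Coords}. Briefly, $(\rho_0,u_0)\in S^N$ means that \eqref{Rate} holds and $u_0,\nabla\ell(\rho_0)\in X^N(\Omega_0)$. A dissipative solution is a distributional solution on all of $\R^d$ with bounded density and $H(t)\leq H(0)$.

\begin{thm}[Local well-posedness of \eqref{EK}]\label{thm:Main}
Assume \eqref{Hyp} and let $N>d+\sigma+4$ be an even integer. For every $(\rho_0,u_0)\in S^N$ there exist $T>0$ and a dissipative solution $(\rho,u)$ of \eqref{EK} on $[0,T]$ with the following properties.
\begin{enumerate}
\item For all $t\in[0,T]$ we have $(\rho,u)(t)\in S^N$, and \eqref{EK} holds classically in $\Omega_t:=\{\rho(t)>0\}$. The flow $\eta(t)$ of $u$ is a $C^2$ diffeomorphism from $\overline{\Omega}_0$ onto $\overline\Omega_t$, and
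\[
\eta\in C^1([0,T];X^N(\Omega_0)),\qquad (\nabla\ell)\circ\eta\in C([0,T];X^N(\Omega_0)).
\]
\item The mass, momentum and energy are constant.
\item There is no other dissipative solution with these data (velocities being compared where $\rho>0$).
\item If the data lie in $S^p$ for an even $p>N$, then \textup{(1)} holds with $p$ in place of $N$, for the same $T$. In particular, if $\Omega_0$ is smooth and $\ell(\rho_0),u_0\in C^\infty(\overline\Omega_0)$, then the free boundary is smooth and $\ell,u$ are smooth up to it.
\end{enumerate}
\end{thm}

Subject to the proviso on~\cite{LY}, we know of no earlier construction of classical solutions of \eqref{EK} with a moving vacuum boundary for general data, even for $d=1$ and $K=1$. Part (3) shows that no boundary condition has been chosen: the equations and the energy inequality determine the motion of the edge. It is a consequence of the following Lipschitz estimate at the level of the energy.

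\begin{thm}[Stability among dissipative solutions]\label{thm:Stab}
Let $(\rho^*,u^*)$ be the solution constructed in Theorem~\ref{thm:Main}. Then $\ell(\rho^*)$ and $u^*+i\nabla\ell(\rho^*)$ extend from the fluid region to bounded $C^1$ functions $L$ and $Z$ on $[0,T]\times\R^d$, with $L<0$ off the support of $\rho^*$, so that every dissipative solution $(\rho,u)$ on $[0,T']$, $T'\leq T$, satisfies
\begin{equation}\label{StabEst}
\sup_{t\in[0,T']}\int\rho\bigl(|z-Z|^2+|\ell-L|^2\bigr)\,dx\leq C\int\rho\bigl(|z-Z|^2+|\ell-L|^2\bigr)\,dx\,\Big|_{t=0}.
\end{equation}
The constant depends only on $K$, $g$, $(\rho^*,u^*)$ and an upper bound for $\rho$. If the two solutions have the same initial data, they coincide.
\end{thm}

\begin{rem}
Relative energy estimates for \eqref{EK} were proved in~\cite{DFM,GLT,GT,BGL} for reference solutions with positive density, and the term $\rho|z-Z|^2$ is taken from~\cite{BGL}. What allows vacuum here is the continuation of $\ell(\rho^*)$ to negative values. For weak-strong uniqueness with vacuum in the absence of capillarity, see~\cite{GJW}.
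\end{rem}

\begin{rem}
Given the hypothesis on $K$, the hypothesis on $g$ in \eqref{Hyp} is necessary for smooth solutions as in part (4), since the momentum equation makes $\nabla g(\rho)$ smooth up to the boundary. We do not claim that the bound on $N$ is optimal. Rates other than \eqref{Rate}, such as a positive contact angle, are not treated.
\end{rem}

\subsection*{Outline of the proof}
We share two ideas with~\cite{HM}, and follow it in the second. Regularity is measured with the derivative that flattens the degeneracy. A logarithmic derivative of the solution, which records its rate of vanishing, is evolved as an independent unknown by its own Schr\"odinger equation, and its meaning is restored only at the end. Here the flattened derivatives are $Y_j:=\sqrt a\,\partial_j$, and the independent unknown is the variable $z$ of~\cite{BDD}. The operator $A$ governing $z$ is symmetric in $L^2(\rho\,dx)$, as observed in~\cite{BCNV}.

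Three obstacles remain. First, $A$ is not elliptic when $d\geq2$, since it does not control $\curl z$. However, $\curl z$ is the vorticity, which Kelvin's theorem expresses through the flow map. We therefore add a weighted curl-curl operator to $A$ and subtract its known value. The completed operator is
\begin{equation}\label{Flat}
(Bz)_j=-Y_k^*Y_kz_j+2[Y_j,Y_k]z_k,
\end{equation}
with adjoints taken in $L^2(\rho\,dx)$.

Second, the $Y_j$ do not commute when $d\geq2$, so they are not coordinate derivatives as in~\cite{HM}. Near the boundary the commutator in \eqref{Flat} is as strong as the first term, and every differentiation produces another copy of it. We show that $B$ is nevertheless coercive at every order, because of the exact identity \eqref{Coercive} below.

Third, the boundary moves. In Lagrangian coordinates $B$ is self-adjoint on a fixed Hilbert space, and its coefficients depend only on the flow map $\eta$. The forcing is two derivatives rougher than $z$, but $\eta_t=\Re z$ allows us to differentiate it in time at no cost. This recovers the two derivatives, in the spirit of~\cite{OT}, and Kato's method~\cite{Kato} then applies. Unlike in~\cite{HM}, analyticity is not needed. The boundary is at finite flattened distance, so finitely many derivatives in $L^2(\rho\,dx)$ give pointwise control up to the edge.

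Section~\ref{sect:Coords} sets up the Lagrangian system, and Section~\ref{sect:Prelims} collects estimates in weighted spaces. The supporting computations are in Appendices~\ref{app:Comp} and~\ref{app:Multi}. Section~\ref{sect:Linear} contains the elliptic and Schr\"odinger estimates for $B$. We solve the Lagrangian system in Section~\ref{sect:Existence} and return to \eqref{EK} in Section~\ref{sect:Invert}. Theorem~\ref{thm:Stab} is proved in Section~\ref{sect:Stab}.

\section{Reformulation of the problem}\label{sect:Coords}

We sum over repeated spatial indices, and write $(\nabla f)_{jk}=\partial_jf_k$ and $D_t=\partial_t+u\cdot\nabla$. The functions $a,a',G'$ are evaluated at $\ell$ unless stated otherwise. The inverse $\varrho$ of the map $\rho\mapsto\ell(\rho)$ satisfies
\begin{equation}\label{varrho}
\varrho'=\varrho/a.
\end{equation}
By \eqref{Hyp}, $\varrho(\ell)^{1/\sigma}$ is therefore $\ell$ times a smooth positive function. In particular, $\rho\approx\ell^\sigma$ and $a\approx\ell$ for bounded $\rho$.

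\subsection{Changes of variable}
In the fluid region, \eqref{EK} reads
\begin{equation}\label{EK2}
D_t\ell=-a\dv u,\qquad D_tu=Aw-G'w,
\end{equation}
where
\begin{equation}\label{A-def}
Az:=\nabla(a\dv z)+(\nabla z)w=a\nabla\dv z+a'w\dv z+(\nabla z)w.
\end{equation}
The gradient of the first equation in \eqref{EK2} is
\begin{equation}\label{w-eqn}
D_tw=-Au,
\end{equation}
and hence
\begin{equation}\label{z-eqn}
D_tz=-iAz-G'w.
\end{equation}
For a vector field $z$ and an antisymmetric matrix field $c$, define
\[
(\curl z)_{kj}:=\partial_kz_j-\partial_jz_k,\qquad(\delta c)_j:=\tfrac1\rho\partial_k(\rho a\,c_{kj})=a\partial_kc_{kj}+(1+a')w_kc_{kj}.
\]
The operator $B:=A+\delta\curl$ is then
\begin{equation}\label{B-def}
(Bz)_j=a\Delta z_j+(1+a')w\cdot\nabla z_j+a'V_{jk}z_k,\qquad V_{jk}:=w_j\partial_k-w_k\partial_j.
\end{equation}
Let $\alpha$ solve
\begin{equation}\label{alpha}
D_t\alpha+(\nabla u)\alpha=0,\qquad\alpha(0)=u_0,
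\end{equation}
and put $\omega:=\curl\alpha$. Since $D_tu$ is a gradient, Kelvin's theorem gives $\curl z=\omega$. Thus
\begin{equation}\label{z-eqn2}
D_tz=-iBz+F,\qquad F:=i\delta\omega-G'w.
\end{equation}

Now write $\Omega=\Omega_0$ and $r=\ell(\rho_0)$, and let $\eta$ be the flow of $u$. Conservation of mass, $\rho\circ\eta=\rho_0/\det\nabla\eta$, and \eqref{alpha} give
\begin{equation}\label{Lagr}
\ell\circ\eta=r\lambda(r,\det\nabla\eta),\qquad\alpha\circ\eta=(\nabla\eta)^{-1}u_0,\qquad\omega\circ\eta=(\nabla\eta)^{-1}(\curl u_0)(\nabla\eta)^{-\mathsf T},
\end{equation}
where $\lambda$ is smooth and positive and $\lambda(r,1)=1$.

For an arbitrary diffeomorphism $\eta$, we take \eqref{Lagr} and $w=\nabla\ell$ as the \emph{definition} of the coefficients in $B$ and $F$. We denote the pullbacks of $B,F$ to $\Omega$ by $B(\eta),F(\eta)$. With $\jet f:=(f,\nabla f,r\nabla^2f)$, they have the form
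\begin{equation}\label{Structure}
B(\eta)z=\Phi_1(r,\nabla r,\jet\eta)\,\jet z,\qquad F(\eta)=\Phi_2(r,\nabla r,\jet\eta,\jet u_0),
\end{equation}
where $\Phi_1,\Phi_2$ are smooth for $\det\nabla\eta>0$. Keeping the letter $z$ for the pullback, we arrive at
\begin{equation}\label{System}
\begin{cases}
\eta_t=\Re z,&\eta(0)=\id,\smallskip\\
z_t=-iB(\eta)z+F(\eta),\quad&z(0)=u_0+i\nabla r.
\end{cases}
\end{equation}
The identities $\Im z=w$ and $\curl z=\omega$ are not imposed in \eqref{System}. They will be recovered in Section~\ref{sect:Invert}.

\subsection{Function spaces}
We call $(\Omega,r)$ an \emph{admissible pair} if $\Omega$ is a bounded open set with $C^2$ boundary, and $r\in C^2(\overline\Omega)$ satisfies $0<r<\ell(\infty)$ in $\Omega$ and $r=0$, $\nabla r\neq0$ on $\partial\Omega$. Let $L^p_q:=L^p(\Omega;r^q\,dx)$, and let $H^s_q$ consist of the functions whose distributional derivatives of order at most $s$ lie in $L^2_q$. For integers $n\geq0$, set
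\[
X^n=X^n(\Omega):=H^n_{\sigma+n},\qquad\text{and write}\qquad n_0:=d+\sigma.
\]
Thus $X^n$ counts $n$ flattened derivatives $\sqrt r\,\partial_j$. The same scale is used for the Euler equations in~\cite{IT}. On $X^0$ we use the inner product $\la f,h\ra:=\int\varrho(r)f\cdot\bar h\,dx$, with norm $\|\cdot\|$.

We also fix a real linear extension operator $E$, bounded from $C^j(\overline\Omega)$ to $C^j(\R^d)$ for $j=0,1,2$, whose values are supported in a fixed ball.

\subsection{The initial data set $S^N$}
\begin{df}[The data set $S^N$]
A pair $(\rho_0,u_0)$ belongs to $S^N$ if there is an admissible pair $(\Omega,r)$ with $\rho_0=\varrho(r)$ in $\Omega$, $\rho_0=0$ outside $\Omega$, and $u_0,\nabla r\in X^N(\Omega)$.
\end{df}

No compatibility conditions are required. Any smooth bounded domain, with any smooth admissible $r$ and any $u_0\in C^\infty(\overline\Omega)$, gives data in every $S^N$.

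\begin{ex}[Two drops]
For $d=1$, $K=\frac12$ and $g=-\rho$, there is a steady solution $\rho=c\cos^2(x/\sqrt2)$ on $|x|<\pi/\sqrt2$. It is the square of the breather profile in~\cite{HM}. For $K=1$ and $g=0$, there is a spreading solution
\[
\ell=R^{-d/2}\bigl(1-|x|^2/R^2\bigr)_+,\qquad u=\dot Rx/R,\qquad\ddot R=2(d+2)R^{-d-3},
\]
whose boundary is accelerated by capillarity alone. Both lie in every $S^N$.
\end{ex}

\subsection{Existence for $\eta,z$}
\begin{thm}\label{thm:System}
Let $N>n_0+4$ be even and $(\rho_0,u_0)\in S^N$. Then there exist $T\in(0,1]$ and a solution
\[
\eta\in C^1([0,T];X^N),\qquad z\in C([0,T];X^N)\cap C^1([0,T];X^{N-2})
\]
of \eqref{System} such that $\tilde\eta:=\id+E(\eta-\id)$ satisfies $|\nabla\tilde\eta-I|\leq\frac12$ on $\R^d$. The time $T$ is bounded below in terms of $K$, $g$, $N$ and upper bounds for $\max\rho_0$, $\|z(0)\|_{X^N}$ and the geometric constants of $(\Omega,r)$ defined in Section~\ref{sect:Prelims}.
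\end{thm}

\subsection{Dissipative solutions}
Let $\Lambda(\rho):=\int_0^\rho\sqrt{K(s)}\,ds$. For a rough density we interpret $w=\nabla\ell$ as $\rho^{-1/2}\nabla\Lambda(\rho)$ on $\{\rho>0\}$ and as zero elsewhere. We read $K|\nabla\rho|^2$ as $\rho|w|^2$, and define $A$ by the last expression in \eqref{A-def}.

\begin{df}\label{df:Weak}
A \emph{dissipative solution} on $[0,T]$ is a measurable pair $(\rho,u)$ such that $\rho\geq0$ is bounded, $\rho\in C([0,T];L^1(\R^d))$, and $\sqrt\rho\,u$, $\nabla\Lambda(\rho)$ are bounded in $L^2(\R^d)$ for $t\in[0,T]$. In addition, for all $t\in[0,T]$ we require $H(t)\leq H(0)$ and
\begin{align}
\Bigl[\int\rho\psi\Bigr]_0^t&=\int_0^t\!\!\int\rho\,D_t\psi,\label{Weak1}\\
\Bigl[\int\rho u\cdot\phi\Bigr]_0^t&=\int_0^t\!\!\int\rho\bigl(u\cdot D_t\phi+w\cdot A\phi-G'w\cdot\phi\bigr)\label{Weak2}
\end{align}
for all scalar $\psi$ and vector-valued $\phi$ in $C^\infty_c([0,T]\times\R^d)$.
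\end{df}

Equation \eqref{Weak2} is the usual weak form with the Korteweg stress tensor; see Appendix~\ref{app:Comp}.

\section{Some preliminary estimates}\label{sect:Prelims}

Let $(\Omega,r)$ be admissible. We use two known inequalities. The first is Hardy's inequality~\cite[Chapter~8]{Kuf}: for $q>-1$,
\begin{equation}\label{Hardy}
\|f\|_{L^2_q}\lesssim\|f\|_{H^1_{q+2}}.
\end{equation}
The second is the weighted Sobolev--Morrey inequality: for $q\geq0$,
\begin{equation}\label{Sob1}
\|f\|_{L^p_q}+\|\nabla f\|_{L^p_q}\gtrsim
\begin{cases}
\|f\|_{L^{p^*}_q}&\text{if }1\leq p<d+q,\ \ \frac1{p^*}=\frac1p-\frac1{d+q},\smallskip\\
\|f\|_{C(\overline\Omega)}&\text{if }d+q<p<\infty.
\end{cases}
\end{equation}
On a half-space this is~\cite[Theorems 1.3 and 1.6]{CR}. It transfers to $\Omega$ by boundary charts and the density of smooth functions~\cite[Chapter 7]{Kuf}. Iterating, we obtain
\begin{equation}\label{Sob}
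H^s_q\subset L^p_q\ \ \text{if }2\leq p<\infty,\ \tfrac1p>\tfrac12-\tfrac s{d+q},\qquad\qquad H^s_q\subset C(\overline\Omega)\ \ \text{if }s>\tfrac{d+q}2.
\end{equation}

By the \emph{geometric constants} of $(\Omega,r)$ we mean the constants in \eqref{Hardy} and \eqref{Sob1}, the norms of $E$, and $\sup_\Omega|x|$. They stay bounded on a family of pairs $(\tilde\eta(\Omega),r')$ if $\tilde\eta-\id$ is bounded in $C^2(\R^d)$, $|\nabla\tilde\eta-I|\leq\frac12$ and $r'\circ\tilde\eta\approx r$ uniformly.

The next proposition is proved in Appendix~\ref{app:Multi}. Whenever we compose with a smooth function $\Phi$, its argument is understood to stay in a fixed compact subset of the domain of $\Phi$.

\begin{prop}\label{prop:Nonlinear}
Let $i,j,n,p$ be non-negative integers with $n\leq p$.
\begin{enumerate}
\item Embeddings. We have $X^{n+1}\subset X^n$, and $\nabla\colon X^{n+2}\to X^n$ is bounded. If $n>n_0+2j$, then $X^n\subset C^j(\overline\Omega)$.
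\item Products. If $i,j\leq n$ and $p>n_0+1+2(i+j-n)$, then
\begin{equation}\label{Product}
\|\nabla^ib\,\nabla^jf\|_{L^2_{\sigma+n}}\lesssim\|b\|_{X^p}\|f\|_{X^n}.
\end{equation}
In particular, $X^p\cdot X^n\subset X^n$ if $p>n_0+1$.
\item Composition. If $n>n_0$, then $f\mapsto\Phi(f)$ is smooth on $X^n$, and it and its derivatives are bounded on bounded sets. If $n>n_0+2$, then
\begin{equation}\label{Tame}
\|\Phi(f)\|_{X^n}\leq C(\|f\|_{X^{n-1}})\bigl(1+\|f\|_{X^n}\bigr).
\end{equation}
\item An equivalent norm. If $\nabla r\in X^p$ and $p>n_0+1$, then $\|f\|_{X^{n+2}}\approx\|\jet f\|_{X^n}$.
\item Change of variables. Let $p>n_0+3$ and let $(\Omega',r')$ be admissible. If $\eta\in X^p(\Omega)$ is a $C^1$ diffeomorphism from $\overline\Omega$ onto $\overline{\Omega'}$ with $r'\circ\eta\approx r$, then $\|f\|_{X^n(\Omega')}\approx\|f\circ\eta\|_{X^n(\Omega)}$.
\end{enumerate}
\end{prop}

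\section{Linear estimates}\label{sect:Linear}

\subsection{The elliptic problem}
Fix an admissible pair $(\Omega,r)$, and let $B$ be given by \eqref{B-def} with $\ell=r$, $w=\nabla r$ and $\rho=\varrho(r)$.

\begin{prop}\label{prop:Elliptic}
The operators $B$, $\delta\curl$ and $A$ are symmetric on $X^2$ for $\la\cdot,\cdot\ra$.

Suppose further that $\nabla r\in X^p$ with $p>n_0+4$, and let $0\leq n\leq p$ and $\kappa\in\R$. If $z\in X^1$ and $(\kappa-B)z=f\in X^n$ in the sense of distributions, then $z\in X^{n+2}$ and
\begin{equation}\label{EllipticEst}
\|z\|_{X^{n+2}}\lesssim_\kappa\|f\|_{X^n}+\|z\|_{X^1}.
\end{equation}
For large $\kappa$, the map $\kappa-B\colon X^{n+2}\to X^n$ is an isomorphism. The size of $\kappa$ and all the bounds depend only on $K$, $p$ and upper bounds for $\max\rho$, $\|\nabla r\|_{X^p}$ and the geometric constants.
\end{prop}

Regularity for scalar operators with this degeneracy goes back to~\cite{BG}. To handle the matrix term in $B$, we place it in a family that is closed under differentiation. For $m\geq0$ and a complex tensor field $v$ with $m+1$ indices, let
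\[
B_mv:=a\Delta v+\bigl(1+(m+1)a'\bigr)w\cdot\nabla v+a'\sum_{\iota=0}^mV^{(\iota)}v,\qquad(V^{(\iota)}v)_{\dots j\dots}:=V_{jk}v_{\dots k\dots},
\]
where the displayed index is in position $\iota$. Then $B_0=B$. When $\partial_l$ falls on the leading coefficient, it produces $a'$ times
\[
w_l\Delta v=V_{lk}\partial_kv+w\cdot\nabla\partial_lv.
\]
Consequently
\begin{equation}\label{Commute}
\nabla B_mv=B_{m+1}\nabla v+(\nabla b)\nabla v,
\end{equation}
where $b$ denotes the array of first order coefficients of $B_m$, a smooth function of $(r,w)$.

Set $q:=\sigma+m$ and
\[
\rho_m:=\rho a^m\approx r^q,\qquad\la v,\phi\ra_m:=\int\rho_m\,v\cdot\bar\phi,\qquad\mathcal E_m:=H^1_{q+1},\qquad\Psi_m(r):=\int_0^r\varrho\,a^ma'\,d\ell.
\]
By \eqref{Hardy} we have $\mathcal E_m\subset L^2_{q-1}$. Cutting off at $r\approx\epsilon$ then shows that $C^\infty_c(\Omega)$ is dense in $\mathcal E_m$.

By \eqref{varrho}, the first two terms of $B_mv$ equal $\rho_m^{-1}\dv(\rho_ma\nabla v)$. Also $\rho_ma'w=\nabla\Psi_m$. For $v\in\mathcal E_m$ and $\phi\in C_c^\infty(\Omega)$, integration by parts therefore gives
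\begin{equation}\label{Form}
-\la B_mv,\phi\ra_m=\fb_m(v,\phi):=\int\rho_ma\,\nabla v\cdot\nabla\bar\phi+\Psi_m\,\mathcal N(v,\phi),
\end{equation}
where, displaying only the index in position $\iota$,
\[
\mathcal N(v,\phi):=\sum_{\iota=0}^m\bigl(\partial_kv_k\,\partial_j\bar\phi_j-\partial_jv_k\,\partial_k\bar\phi_j\bigr).
\]
As $|\Psi_m|\lesssim r^{q+1}$, the form $\fb_m$ is bounded on $\mathcal E_m$. It is also Hermitian.

\begin{lem}\label{lem:Garding}
For large $\kappa$, we have $\|v\|_{\mathcal E_m}^2\lesssim\fb_m(v,v)+\kappa\la v,v\ra_m$ for all $v\in\mathcal E_m$.
\end{lem}
\begin{proof}
By \eqref{varrho}, $(\varrho a^{m+1})'=\varrho a^m+(m+1)\varrho a^ma'$. Hence
\begin{equation}\label{Coercive}
\rho_ma-(m+1)\Psi_m=\int_0^r\varrho\,a^m\,d\ell\approx r^{q+1}.
\end{equation}
Choose a smooth function $0\leq\chi(r)\leq1$, equal to $1$ near $r=0$ and supported in an interval $[0,r_1]$ on which $a'>0$. Then $\chi\Psi_m\geq0$. Since $\mathcal N(v,v)\geq-(m+1)|\nabla v|^2$, the identity \eqref{Coercive} yields
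\[
\rho_ma|\nabla v|^2+\chi\Psi_m\mathcal N(v,v)\geq\Bigl[(1-\chi)\rho_ma+\chi\int_0^r\varrho\,a^m\,d\ell\Bigr]|\nabla v|^2\gtrsim r^{q+1}|\nabla v|^2.
\]
In the remaining term $\int(1-\chi)\Psi_m\mathcal N(v,v)$ we reverse the integration by parts. Its coefficient vanishes near the boundary, so it is $O(\|v\|_{L^2_q}\|\nabla v\|_{L^2_{q+1}})$. It is absorbed by taking $\kappa$ large.
\end{proof}

\begin{lem}\label{lem:OneStep}
If $v\in\mathcal E_m$ and $B_mv\in L^2_q$, then $\nabla v\in\mathcal E_{m+1}$ and
\begin{equation}\label{OneStep}
\|\nabla v\|_{\mathcal E_{m+1}}\lesssim\|B_mv\|_{L^2_q}+\|v\|_{\mathcal E_m}.
\end{equation}
The constant depends only on $K$, $m$, $\max\rho$, $\|r\|_{C^2}$ and the constants in \eqref{Hardy}.
\end{lem}
\begin{proof}
\emph{Step 1: the estimate.} Assume that $\nabla v\in\mathcal E_{m+1}$. By \eqref{Commute} and \eqref{Form}, for $\phi\in C^\infty_c(\Omega)$,
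\[
\fb_{m+1}(\nabla v,\phi)=\int B_mv\cdot\dv(\rho_{m+1}\bar\phi)+\la(\nabla b)\nabla v,\phi\ra_{m+1}.
\]
Here $\nabla b$ is bounded and $|\dv(\rho_{m+1}\phi)|\lesssim r^{q+1}|\nabla\phi|+r^q|\phi|$. By \eqref{Hardy}, the right side is bounded by a multiple of $(\|B_mv\|_{L^2_q}+\|v\|_{\mathcal E_m})\|\phi\|_{\mathcal E_{m+1}}$. Letting $\phi\to\nabla v$ and applying Lemma~\ref{lem:Garding} gives \eqref{OneStep}.

\emph{Step 2: reduction to smooth forcing.} Take $\kappa$ as in Lemma~\ref{lem:Garding} and write $\fb:=\fb_m+\kappa\la\cdot,\cdot\ra_m$. Approximate $(\kappa-B_m)v$ in $L^2_q$ by functions in $C_c^\infty(\Omega)$. The corresponding Lax--Milgram solutions converge to $v$ in $\mathcal E_m$. If their gradients lie in $\mathcal E_{m+1}$, then Step 1 applied to their differences proves the lemma. So it suffices to show, without any bound, that $\nabla v\in\mathcal E_{m+1}$ when $f:=(\kappa-B_m)v\in C^\infty_c(\Omega)$. Interior regularity gives $v\in H^2_{\mathrm{loc}}$.

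\emph{Step 3: tangential derivatives.} Each $V=V_{jk}$ is a divergence-free vector field of class $C^1(\overline\Omega)$, and $Vr=0$. Its flow $e^{hV}$ therefore preserves $r$ and Lebesgue measure, and has differential $I+O(h)$. Write $v_h:=v\circ e^{hV}$. The coefficients of $\fb$ depend only on $r$, so for $\phi\in\mathcal E_m$ we have
\[
\fb(v_h,\phi)=\fb(v,\phi_{-h})+O(|h|\|\phi\|_{\mathcal E_m})=\la f_h,\phi\ra_m+O(|h|\|\phi\|_{\mathcal E_m}).
\]
Subtracting $\fb(v,\phi)=\la f,\phi\ra_m$ and taking $\phi=v_h-v$, we find $\|v_h-v\|_{\mathcal E_m}=O(h)$. Thus $V_{jk}v\in\mathcal E_m$. In particular, $V_{jk}v$ and $r\nabla V_{jk}v$ lie in $L^2_q$.

\emph{Step 4: the normal derivative.} We work on a collar $\{r<r_0\}$ where $|w|\gtrsim1$. Let $\nu:=w/|w|^2$ and $v^\perp:=w\cdot\nabla v$. We have
\begin{equation}\label{Split}
|w|^2\partial_k=w_k\,w\cdot\nabla+w_jV_{jk},\qquad|w|^2\Delta v=w\cdot\nabla v^\perp+\tfrac12V_{jk}V_{jk}v+O(|\nabla v|).
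\end{equation}
By Step 3, the equation for $v$ becomes
\begin{equation}\label{NormalODE}
a\,\nu\cdot\nabla v^\perp+\bigl(1+(m+1)a'\bigr)v^\perp=\Gamma,\qquad\Gamma\in L^2_q.
\end{equation}
The flow of $\nu$ gives $C^1$ coordinates $(r,y)$ on the collar, with Jacobian comparable to $1$. In these coordinates \eqref{NormalODE} reads $\partial_r(\rho_ma\,v^\perp)=\rho_m\Gamma$.

For almost every $y$ the right side is integrable in $r$, so $\rho_ma\,v^\perp$ has a limit as $r\to0$. The limit is zero, because $\int r^{q+1}|v^\perp|^2\,dr<\infty$ and $r^{-q-1}$ is not integrable. Hence
\[
|v^\perp(r,y)|\lesssim\int_0^1s^q|\Gamma(sr,y)|\,ds,\qquad\|v^\perp\|_{L^2_q}\lesssim\|\Gamma\|_{L^2_q}\int_0^1s^{\frac{q-1}2}\,ds<\infty.
\]
Now \eqref{NormalODE} gives $r\,\nu\cdot\nabla v^\perp\in L^2_q$. Moreover $rV_{jk}v^\perp=r\,w\cdot\nabla V_{jk}v+O(r|\nabla v|)\in L^2_q$. The first identity in \eqref{Split} then shows that $r\nabla v^\perp\in L^2_q$, and a second application shows that $r\nabla^2v\in L^2_q$. Thus $\nabla v\in\mathcal E_{m+1}$.
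\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Elliptic}]
The three operators map $X^2$ to $X^0$ by \eqref{Hardy}. For $z\in X^2$, the identities $-\la Bz,\phi\ra=\fb_0(z,\phi)$ and
\[
-\la\delta\curl z,\phi\ra=\tfrac12\int\rho a\,(\curl z)_{kj}(\curl\bar\phi)_{kj}
\]
extend by density to all $\phi\in\mathcal E_0=X^1$. This proves symmetry.

Let $z$ be as in the statement, and suppose that $z\in X^{m+1}$ for some $0\leq m\leq n$. Then $\nabla^mz\in\mathcal E_m$. Iterating \eqref{Commute} gives
\[
B_m\nabla^mz=\nabla^m(\kappa z-f)+R_m,
\]
where $R_m$ is a sum of terms $\nabla^ib\,\nabla^jz$ with $i+j=m+1$ and $1\leq i,j\leq m$. This commutation formula holds for $z\in H^{m+1}_{\mathrm{loc}}$ by local approximation.

We have $b\in X^p$ and $p>n_0+3$, so \eqref{Product} gives $\|R_m\|_{L^2_{\sigma+m}}\lesssim\|z\|_{X^m}$. Lemma~\ref{lem:OneStep} now yields $z\in X^{m+2}$ and
\[
\|z\|_{X^{m+2}}\lesssim\|f\|_{X^m}+\|z\|_{X^{m+1}}.
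\]
Induction on $m$ proves \eqref{EllipticEst}.

Finally, $B\colon X^{n+2}\to X^n$ is bounded by Proposition~\ref{prop:Nonlinear}. For large $\kappa$, Lemma~\ref{lem:Garding} and the Lax--Milgram theorem provide a unique solution $z\in X^1$ of $(\kappa-B)z=f$, with $\|z\|_{X^1}\lesssim\|f\|$. Together with \eqref{EllipticEst}, this gives the isomorphism.
\end{proof}

\subsection{The Schr\"odinger problem}
The next estimate allows the forcing to be two derivatives rougher than the solution.

\begin{prop}\label{prop:Evolution}
Let $p\geq4$ be even, $T\leq1$ and $\kappa\in\R$. For $t\in[0,T]$ let $B(t)$ be symmetric on $X^2$, and set $S:=\kappa-B$. Suppose that for each even $n\leq p-2$, the map $S(t)\colon X^{n+2}\to X^n$ is an isomorphism, of class $W^{1,\infty}$ in $t$. Suppose also that the norms of $S$ and $S^{-1}$ are at most $C_0$, and the norm of $S_t$ is at most $C_1$.

Then for $z_0\in X^p$ and $F\in W^{1,\infty}((0,T);X^{p-2})$, the problem
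\[
z_t=-iBz+F,\qquad z(0)=z_0,
\]
has a solution $z\in C([0,T];X^p)\cap C^1([0,T];X^{p-2})$, which is unique in $L^\infty_tX^2\cap W^{1,\infty}_tX^0$. For even $2\leq n\leq p$,
\begin{equation}\label{EvolEst}
\|z(t)\|_{X^n}\leq Ce^{CC_1t}\Bigl(\|z_0\|_{X^n}+\|F(0)\|_{X^{n-2}}+\int_0^t\|F_t\|_{X^{n-2}}\,ds\Bigr),
\end{equation}
where $C$ depends only on $C_0,\kappa,p$.
\end{prop}
\begin{proof}
Uniqueness holds because the difference of two solutions has constant $X^0$ norm. The function $\zeta:=z-iS^{-1}F$ must solve
\[
\zeta_t=i(S-\kappa)\zeta+f,\qquad f:=\kappa S^{-1}F-i(S^{-1}F)_t,
\]
and
\begin{equation}\label{f-est}
\|f\|_{X^n}\lesssim(1+C_1)\|F\|_{X^{n-2}}+\|F_t\|_{X^{n-2}}.
\end{equation}

Being symmetric and onto, $S(t)$ is self-adjoint on $X^0$ with domain $X^2$. For $2j\leq p$, the domain of $S(t)^j$ is $X^{2j}$, and $\|S(t)^j\zeta\|\approx\|\zeta\|_{X^{2j}}$. The operator $S_\epsilon:=S(1+\epsilon^2S^2)^{-1}$ is self-adjoint on $X^0$ and commutes with $S$. It is bounded on $X^p$ and norm continuous in $t$.

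Let $\zeta^\epsilon$ solve the linear ODE in $X^p$ obtained by replacing $S$ with $S_\epsilon$ in the equation for $\zeta$, keeping $f$ and the data. Then
\[
\tfrac d{dt}\|S^j\zeta^\epsilon\|\leq\|(S^j)_t\zeta^\epsilon\|+\|S^jf\|\leq CC_1\|S^j\zeta^\epsilon\|+\|S^jf\|.
\]
Since $\|(S-S_\epsilon)\zeta^\epsilon\|\leq\epsilon\|S^2\zeta^\epsilon\|$, the family $\zeta^\epsilon$ is Cauchy in $C([0,T];X^0)$. Its limit $\zeta$ is a solution, is weakly continuous in $X^p$, and satisfies
\begin{equation}\label{Gronwall}
\|(S^j\zeta)(t)\|\leq e^{CC_1|t-t_0|}\Bigl(\|(S^j\zeta)(t_0)\|+\Bigl|\int_{t_0}^t\|S^jf\|\,ds\Bigr|\Bigr)
\end{equation}
for $t_0=0$. The construction can start at any time and run in either direction, so by uniqueness \eqref{Gronwall} holds for all $t_0$. Weak continuity and \eqref{Gronwall} with $2j=p$ give $\zeta\in C([0,T];X^p)$. The claims for $z$ follow from \eqref{f-est}, \eqref{Gronwall} and the equation.
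\end{proof}

\section{Proof of Theorem~\ref{thm:System}}\label{sect:Existence}

Constants in this section depend only on the quantities listed in Theorem~\ref{thm:System}. Note that $N\geq6$, that $X^N\subset C^2(\overline\Omega)$, and that $X^{N-4}\subset L^\infty$.

Let $\mathcal U$ be the set of real $\eta$ with $\|\eta-\id\|_{X^N}<\epsilon_0$. For small $\epsilon_0$ and $\eta\in\mathcal U$ we have $|\nabla\tilde\eta-I|\leq\frac12$, so $\tilde\eta$ is a $C^2$ diffeomorphism of $\R^d$. By \eqref{Structure} and Proposition~\ref{prop:Nonlinear}, the maps
\begin{equation}\label{Smooth}
\eta\mapsto B(\eta)\in\mathcal L(X^{n+2},X^n)\quad(0\leq n\leq N-2),\qquad\eta\mapsto F(\eta)\in X^{N-2}
\end{equation}
are smooth on $\mathcal U$, with bounded derivatives.

Similarly $w\circ\eta\in X^{N-2}\subset C^1(\overline\Omega)$, so the pair $(\eta(\Omega),\ell)$ is admissible. Since $\eta$ carries $\rho_0\,dx$ to $\rho\,dx$, Proposition~\ref{prop:Elliptic} on $\eta(\Omega)$ shows that $B(\eta)$ is symmetric on $X^2(\Omega)$. Fix $\kappa$ so that the isomorphism statement of Proposition~\ref{prop:Elliptic} holds for $B(\id)$. After decreasing $\epsilon_0$, a Neumann series shows that $\kappa-B(\eta)\colon X^{n+2}\to X^n$ is invertible for $n\leq N-2$, uniformly in $\eta\in\mathcal U$.

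For $M\geq1$ and $T\leq1$ with $MT<\epsilon_0$, let
\[
\mathcal K:=\bigl\{u\in C([0,T];X^2)\ \text{real}:\ \|u(t)\|_{X^N}\leq M\text{ for all }t\bigr\}.
\]
This set is complete in the metric of $C([0,T];X^2)$. Each $u\in\mathcal K$ is weakly continuous in $X^N$, hence strongly measurable. So $\eta:=\id+\int_0^tu\,ds$ lies in $W^{1,\infty}_tX^N$ and takes values in $\mathcal U$.

Proposition~\ref{prop:Evolution}, with $C_1\lesssim M$, gives a solution $z$ of the second equation in \eqref{System} with
\[
\sup_{t\in[0,T]}\|z\|_{X^N}\leq Ce^{CMT}(1+MT),
\]
where $C\geq1$ is independent of $M$ and $T$. If $M=4C$ and $T$ is small, the map $u\mapsto\Re z$ sends $\mathcal K$ to itself.

Let $u^1,u^2\in\mathcal K$ give rise to $\eta^1,\eta^2$ and $z^1,z^2$. The difference $z^1-z^2$ has zero initial data and solves the linear equation with operator $B(\eta^1)$ and forcing
\[
\tilde F:=-i\bigl(B(\eta^1)-B(\eta^2)\bigr)z^2+F(\eta^1)-F(\eta^2)\in W^{1,\infty}_tX^{N-4},\qquad\tilde F(0)=0.
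\]
The functions $\jet\eta^1,\jet\eta^2,\jet u^1,\jet u^2,\jet z^2,\jet z^2_t$ are bounded in $X^{N-4}\subset L^\infty$. Hence \eqref{Structure} gives the pointwise bound
\[
|\tilde F_t|\lesssim_M|\jet(u^1-u^2)|+|\jet(\eta^1-\eta^2)|.
\]
Applying \eqref{EvolEst} with $p=N-2$ and $n=2$, we obtain
\[
\sup_{t\in[0,T]}\|z^1-z^2\|_{X^2}\lesssim_MT\sup_{t\in[0,T]}\|u^1-u^2\|_{X^2}.
\]
For small $T$ the map is therefore a contraction. At its fixed point $u=\Re z\in C([0,T];X^N)$, and so $\eta\in C^1([0,T];X^N)$. \qed

\section{Proof of Theorem~\ref{thm:Main}}\label{sect:Invert}

Let $(\eta,z)$ be given by Theorem~\ref{thm:System}. Set $\Omega_t:=\eta(t,\Omega)$, define $\ell,\alpha,\omega$ by \eqref{Lagr}, and let $\rho:=\varrho(\ell)$ in $\Omega_t$ and $\rho:=0$ elsewhere. In the first two subsections we regard $z$ as a function on $\Omega_t$, and put $u:=\Re z$ and $w:=\nabla\ell$.

\subsection{Existence}\label{ssec:Exist}
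By construction, the first equation of \eqref{EK2} holds, as do \eqref{w-eqn}, \eqref{alpha} and \eqref{z-eqn2}. We must prove that $\curl u=\omega$ and that
\[
e:=\Im z-w
\]
vanishes. Subtracting \eqref{w-eqn} from the imaginary part of \eqref{z-eqn2} gives
\[
D_te=-\delta(\curl u-\omega).
\]
For the real part we use $\curl w=0$ and $Ae=\nabla(a\dv e+w\cdot e)-(\nabla w)e$, which give
\[
D_tu=\nabla P-(\nabla w)e+\delta\curl e,\qquad P:=a\dv\Im z+w\cdot\Im z-\tfrac12|w|^2-G.
\]

Define $\varphi$ by $D_t\varphi=P+\frac12|u|^2$ and $\varphi(0)=0$, and set $\xi:=u-\alpha-\nabla\varphi$. Then $\curl\xi=\curl u-\omega$. Since $D_t\nabla\varphi+(\nabla u)\nabla\varphi=\nabla D_t\varphi$ and $(\nabla u)u=\frac12\nabla|u|^2$, we obtain the closed system
\begin{equation}\label{Constraints}
\begin{cases}
D_te=-\delta\curl\xi,\smallskip\\
D_t\xi=\delta\curl e-(\nabla w)e-(\nabla u)\xi,
\end{cases}\qquad e(0)=\xi(0)=0.
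\end{equation}

We have $P\circ\eta\in C([0,T];X^{N-2})$, so $e\circ\eta$ and $\xi\circ\eta$ lie in $C^1([0,T];X^{N-4})\subset C^1([0,T];X^2)$. The matrices $\nabla w$ and $\nabla u$ are bounded. By the symmetry of $\delta\curl$, the second order terms in \eqref{Constraints} cancel in the energy identity, leaving
\[
\frac d{dt}\int\rho\bigl(|e|^2+|\xi|^2\bigr)\,dx\lesssim\int\rho\bigl(|e|^2+|\xi|^2\bigr)\,dx.
\]
Hence $e=\xi=0$.

It follows that $z=u+i\nabla\ell$ solves \eqref{z-eqn}. So \eqref{EK} holds classically in $\Omega_t$, with $u,\nabla\ell\in C^2(\overline\Omega_t)$. Proposition~\ref{prop:Nonlinear}(5) gives $(\rho,u)(t)\in S^N$, which proves part (1).

\subsection{Conservation laws}\label{ssec:Cons}
For $f$ of class $C^1$ on the closed fluid region, we have $\frac d{dt}\int\rho f=\int\rho D_tf$. This gives \eqref{Weak1} and conservation of mass. Together with \eqref{EK2} and the symmetry of $A$, it also gives \eqref{Weak2}.

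The pressure $\rho g-Q$ vanishes on $\partial\Omega_t$ and has gradient $\rho G'w$. Taking $\phi$ constant near the fluid in \eqref{Weak2}, we see that momentum is conserved. Likewise,
\[
\frac d{dt}\int Q(\rho)=-\int(\rho g-Q)\dv u=\int\rho\,G'w\cdot u,
\]
whereas \eqref{z-eqn} and the symmetry of $A$ give $\frac d{dt}\int\frac12\rho|z|^2=-\int\rho\,G'w\cdot u$. Thus $H$ is constant.

Finally, $\rho$ is continuous with compact support, and $\Lambda(\rho)$ is Lipschitz on $\R^d$ with gradient $\sqrt\rho\,w$. So $(\rho,u)$ is a dissipative solution, and part (2) holds.

\subsection{Uniqueness and higher regularity}
Part (3) is contained in Theorem~\ref{thm:Stab}, whose proof uses only Sections~\ref{ssec:Exist} and~\ref{ssec:Cons}.

For part (4), let $z$ again denote the function on $\Omega$, and write $z^E:=z\circ\eta^{-1}$. By induction we may assume that $z\in C([0,T];X^p)$ for an even $p\geq N$ and that the data lie in $S^{p+2}$. We must show that $z\in C([0,T];X^{p+2})$.

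Suppose that $z\in C([0,t_0];X^{p+2})$, as is true for $t_0=0$. Then $(\rho,u)(t_0)\in S^{p+2}$, and we may repeat the construction from time $t_0$ with $p+2$ in place of $N$. The new solution agrees with ours by Theorem~\ref{thm:Stab}. Composing with $\eta(t_0)$, we see that $z$ stays continuous in $X^{p+2}$ for a further time. The geometric constants of $(\Omega_t,\ell(t))$ are uniformly bounded, so this time is bounded below as long as $\sup_{[0,t_0]}\|z\|_{X^{p+2}}$ is bounded. It therefore suffices to bound this supremum independently of $t_0$.

We begin with the time derivative. The maps \eqref{Smooth} are smooth on $\mathcal U\cap X^p$, with $p$ in place of $N$. The operator $\kappa-B(\eta(t))$ is invertible from $X^2$ to $X^0$. By \eqref{EllipticEst} on $\Omega_t$ and Proposition~\ref{prop:Nonlinear}(5), it is then invertible from $X^{n+2}$ to $X^n$ for $n\leq p-2$, uniformly in $t$. The function $y:=z_t\in C([0,t_0];X^p)$ solves
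\[
y_t=-iB(\eta)y+\hat F,\qquad\hat F:=-i\bigl(B'(\eta)\Re z\bigr)z+F'(\eta)\Re z,
\]
and $\|\hat F_t\|_{X^{p-2}}\lesssim1+\|y\|_{X^p}$. By \eqref{EvolEst} and Gronwall's inequality, $\|z_t\|_{X^p}\lesssim1$ on $[0,t_0]$.

Now take $n=p+1$ and then $n=p+2$. In each case $z$ and $\eta$ are already bounded in $X^{n-1}$. We apply \eqref{EllipticEst} on $\Omega_t$ to $Bz^E=i(D_tz^E-F)$, and estimate $F(\eta)$ by \eqref{Tame}. This gives
\[
\|z^E\|_{X^n(\Omega_t)}\lesssim1+\|F(\eta)\|_{X^{n-2}}\lesssim1+\|\eta\|_{X^n}.
\]
By the chain rule, $\jet z$ is a smooth function of $r$, $\jet\eta$ and $(z^E,\nabla z^E,\ell\nabla^2z^E)\circ\eta$. By parts (4) and (5) of Proposition~\ref{prop:Nonlinear}, these arguments are $O(1)$ in $X^{n-3}$ and $O(1+\|\eta\|_{X^n})$ in $X^{n-2}$. So \eqref{Tame} yields
\[
\|z(t)\|_{X^n}\lesssim1+\|\eta(t)\|_{X^n}\lesssim1+\int_0^t\|z\|_{X^n}\,ds,
\]
and Gronwall's inequality gives the required bound.

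For smooth data, $\eta$ and $z$ lie in $C([0,T];X^p)$ for every $p$. By \eqref{System}, they are then smooth on $[0,T]\times\overline\Omega$. \qed

\section{Stability among dissipative solutions}\label{sect:Stab}

\subsection{Chain rules}
Let $(\rho,u)$ be a dissipative solution. Since $d\Lambda/d\ell=\sqrt\rho$, for continuous $k$ the function $\int_0^\ell\varrho k$ is a $C^1$ function of $\Lambda(\rho)$, and its gradient is $\rho k(\ell)w$. In particular, with $\Pi:=\int_0^\ell\varrho$,
\begin{equation}\label{SpaceChain}
\nabla\Pi=\rho w,\qquad\nabla(\rho a)=\rho(1+a')w,\qquad\nabla(\rho a\ell)=\rho\bigl((1+a')\ell+a\bigr)w.
\end{equation}
The chain rule in time follows from a convexity argument, as in~\cite{AL}.

\begin{lem}\label{lem:Chain}
Let $h\in C^1([0,\ell(\infty)))$ and $\beta(\rho):=\int_0^\rho h(\ell(s))\,ds$. If $\psi(t,x)$ is $C^1$, and is bounded together with its first derivatives, then
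\[
\Bigl[\int\beta(\rho)\psi\Bigr]_0^t=\int_0^t\!\!\int\beta(\rho)\psi_t+\rho u\cdot\bigl(h(\ell)\nabla\psi+h'(\ell)w\psi\bigr).
\]
\end{lem}
\begin{proof}
For constant $h$ this is \eqref{Weak1}, after mollification and a cutoff at infinity. So let $h(0)=0$. Since $\rho|u||w|$ is integrable, dominated convergence lets us assume that $h$ vanishes near $0$. By linearity we may also assume that $h'\geq0$ and $\psi\geq0$.

Then $h(\ell)\in L^\infty_tH^1$ and $\beta$ is convex. Denoting evaluation at time $s+\tau$ by a superscript, we have
\[
h(\ell)(\rho^\tau-\rho)\leq\beta(\rho^\tau)-\beta(\rho)\leq h(\ell^\tau)(\rho^\tau-\rho),\qquad\rho^\tau-\rho=-\dv\int_s^{s+\tau}\rho u,
\]
with $\rho u\in L^\infty_tL^2$. Multiply by $\psi/\tau$, integrate over $(0,t-\tau)\times\R^d$, and let $\tau\to0$. Both outer terms tend to $\iint\rho u\cdot\nabla(h(\ell)\psi)$. Since $\beta(\rho)\in C_tL^1$, the middle term tends to $[\int\beta\psi]_0^t-\iint\beta\psi_t$.
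\end{proof}

\subsection{Extension of the reference solution}
Let $(\eta,z^*)$ be the solution of \eqref{System} that gives $(\rho^*,u^*)$, and let $\Omega_t=\eta(t,\Omega)$. Extend $r$ to $\tilde r\in C^2(\R^d)$, negative outside $\overline\Omega$ and equal to $-1$ outside a ball. With $\lambda$ as in \eqref{Lagr}, define $L$ and $Z=U+iW$ by
\[
L\circ\tilde\eta:=\tilde r\exp(E\log\lambda),\qquad Z\circ\tilde\eta:=Ez^*.
\]
Then $Z$ has compact support, and $Z,\nabla Z,\nabla^2Z,Z_t,\nabla Z_t$ are continuous. The function $L$ is $C^1$ and constant for large $|x|$. Outside $\Omega_t$ we have $-L\approx\min\{1,\dist(x,\Omega_t)\}$. Moreover, $\tilde\eta$ is the flow of $U$.

Write $L_\pm=\max\{\pm L,0\}$ and consider the residuals
\begin{align*}
R_1&:=Z_t+U\cdot\nabla Z+i\bigl(a(L_+)\nabla\dv Z+a'(L_+)W\dv Z+(\nabla Z)W\bigr)+G'(L_+)W,\\
R_2&:=L_t+U\cdot\nabla L+a(L_+)\dv U,\qquad\qquad R_3:=\nabla L-W.
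\end{align*}
They vanish on $\overline\Omega_t$. Outside $\Omega_t$ we have $a(L_+)=0$, and any term in which a derivative falls on $\exp(E\log\lambda)$ carries a factor of $\tilde r$. So each $R_j$ is there the sum of a term of size $O(|L|)$ and a bounded Lipschitz function that vanishes on $\partial\Omega_t$. Hence $|R_j|\lesssim L_-$. As $\ell\geq0$, we conclude that
\begin{equation}\label{Residual}
|R_1|+|R_2|+|R_3|+|\ell-L_+|\lesssim|\ell-L|.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:Stab}}
From now on $\ell,w,z,D_t,A$ refer to the dissipative solution. Put
\[
\theta:=\ell-L,\qquad\mathcal D:=\int\rho\bigl(|z-Z|^2+\theta^2\bigr)\,dx.
\]

We first estimate $z-Z$. Lemma~\ref{lem:Chain} with $h=G$, $\psi=1$, and the energy inequality, give
\begin{equation}\label{RE1}
\Bigl[\int\tfrac12\rho|z|^2\Bigr]_0^t\leq-\int_0^t\!\!\int\rho\,G'w\cdot u.
\end{equation}
Next take $h=a$, so that $\beta=\Pi$, and $\psi=-\dv W$. Using $w\cdot(u\cdot\nabla W)=u\cdot(\nabla W)w$, we get
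\begin{equation}\label{RE2}
\Bigl[\int\rho w\cdot W\Bigr]_0^t=\int_0^t\!\!\int\rho\bigl(w\cdot D_tW-u\cdot AW\bigr).
\end{equation}
By \eqref{SpaceChain} and integration by parts,
\[
\int\rho\,W\cdot AU=-\int\rho a\dv W\dv U+\int\partial_k\Pi\,\bigl(W_j\partial_jU_k-W_k\partial_jU_j\bigr).
\]
Thus $A$ remains symmetric for the rough density:
\begin{equation}\label{RE3}
\int\rho\,(W\cdot AU-U\cdot AW)=\int\partial_k\Pi\,\partial_j(W_jU_k-U_jW_k)=0.
\end{equation}

By mollification we may take $\psi=\frac12|Z|^2$ in \eqref{Weak1} and $\phi=U$ in \eqref{Weak2}. Combining these with \eqref{RE1}--\eqref{RE3}, we obtain
\[
\Bigl[\int\tfrac12\rho|z-Z|^2\Bigr]_0^t\leq-\Re\int_0^t\!\!\int\rho\,\overline{(z-Z)}\cdot\bigl(D_tZ+iAZ+G'w\bigr).
\]
Since $\rho$ is bounded, the last factor differs from $R_1$ by $O(|z-Z|+|\ell-L_+|)$. By \eqref{Residual}, the right side is at most $C\int_0^t\mathcal D$.

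To estimate $\theta$, apply Lemma~\ref{lem:Chain} to each term of $\rho\theta^2=\rho\ell^2-2\rho\ell L+\rho L^2$. This gives
\[
\Bigl[\int\rho\theta^2\Bigr]_0^t=\int_0^t\!\!\int-2\rho\theta L_t+2\rho u\cdot J,\qquad J:=(\theta+a)(w-\nabla L)+a'\theta w.
\]
As $\theta$ is bounded, \eqref{Residual} implies $|J|\lesssim|w-W|+|\theta|$. We may therefore replace $u$ by $U$, with an error $O(\int_0^t\mathcal D)$. By \eqref{SpaceChain}, we have $\rho J=\nabla(\rho a\theta)-\rho\theta\nabla L$, and so
\[
\Bigl[\int\rho\theta^2\Bigr]_0^t\leq C\int_0^t\mathcal D-2\int_0^t\!\!\int\rho\theta\bigl(L_t+U\cdot\nabla L+a(\ell)\dv U\bigr).
\]
The last factor equals $R_2+O(|\ell-L_+|)=O(|\theta|)$. Altogether $\mathcal D(t)\leq\mathcal D(0)+C\int_0^t\mathcal D$, and Gronwall's inequality gives \eqref{StabEst}.

If the initial data agree, then $\mathcal D\equiv0$. Almost everywhere on $\{\rho>0\}$ we then have $L=\ell>0$, so that $\rho=\rho^*$ and $u=u^*$ there. The two densities have the same mass, so $\rho=\rho^*$ almost everywhere. \qed

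\appendix

\section{Changes of variable}\label{app:Comp}

Denote derivatives in $\rho$ by subscripts. From $\ell_\rho=\sqrt{K/\rho}$ we find
\[
a\ell_\rho=K,\qquad a\ell_{\rho\rho}+\tfrac12\ell_\rho^2=\tfrac12K_\rho,\qquad a'=\frac{K+\rho K_\rho}{2K}.
\]
Therefore $K\Delta\rho+\frac12K_\rho|\nabla\rho|^2=a\dv w+\frac12|w|^2$. The gradient of this expression is $Aw$, which gives \eqref{EK2}.

For \eqref{B-def}, add the identities
\begin{align*}
(Az)_j&=a\partial_j\partial_kz_k+a'w_j\partial_kz_k+w_k\partial_jz_k,\\
(\delta\curl z)_j&=a\Delta z_j-a\partial_j\partial_kz_k+(1+a')(w_k\partial_kz_j-w_k\partial_jz_k).
\end{align*}
Formula \eqref{Flat} follows, since $-Y_k^*Y_k=\rho^{-1}\dv(\rho a\nabla\,\cdot)$ and $2[Y_j,Y_k]=a'V_{jk}$.

The function $\gamma:=\varrho^{1/\sigma}$ is a smooth diffeomorphism from $[0,\ell(\infty))$ onto $[0,\infty)$. Conservation of mass reads
\[
\ell\circ\eta=\gamma^{-1}\bigl(\gamma(r)(\det\nabla\eta)^{-1/\sigma}\bigr),
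\]
which has the form stated in \eqref{Lagr}. The gradient pulls back to $(\nabla\eta)^{-1}\nabla$. Second derivatives of $\eta$, $z$ or $u_0$ arise only in $\nabla\ell$, $a\Delta z$ and $a\partial_k\omega_{kj}$. In each case they come with a factor of $r$, because $\ell\circ\eta$ and $a\circ\eta$ equal $r$ times smooth functions of $(r,\nabla\eta)$. This proves \eqref{Structure}.

Finally, the right side of the momentum equation in \eqref{EK} is the divergence of the Korteweg tensor
\[
\mathbb K=\bigl(\rho\dv(K\nabla\rho)+\tfrac12(K-\rho K_\rho)|\nabla\rho|^2\bigr)I-K\nabla\rho\otimes\nabla\rho.
\]
For a test field $\phi$,
\[
-\int\mathbb K:\nabla\phi=\int\rho K\nabla\rho\cdot\nabla\dv\phi+\tfrac12(K+\rho K_\rho)|\nabla\rho|^2\dv\phi+K\nabla\rho\otimes\nabla\rho:\nabla\phi=\int\rho\,w\cdot A\phi,
\]
in agreement with \eqref{Weak2}.

\section{Multilinear estimates}\label{app:Multi}

H\"older's inequality and \eqref{Sob} give, for integers $s_1,s_2\geq0$,
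\begin{equation}\label{Bilinear}
\|f_1f_2\|_{L^2_q}\lesssim\|f_1\|_{H^{s_1}_q}\|f_2\|_{H^{s_2}_q}\qquad\text{if }s_1+s_2>\tfrac{d+q}2.
\end{equation}
Let $s>\frac{d+q}2$. By \eqref{Bilinear}, $H^s_q$ is an algebra, and its elements multiply $H^c_q$ for $0\leq c\leq s$. Further, \eqref{Sob} gives $\|\nabla^if\|_{L^{2s/i}_q}\lesssim\|f\|_{H^s_q}$ for $1\leq i\leq s$. The chain rule and H\"older's inequality then show that $f\mapsto\Phi(f)$ is bounded on bounded subsets of $H^s_q$. Applying this to the derivatives of $\Phi$ in Taylor's formula shows that the map is smooth.

\begin{proof}[Proof of Proposition~\ref{prop:Nonlinear}]~

\noindent\underline{Proof of (1).} By \eqref{Hardy}, $H^{s+1}_{q+2}\subset H^s_q$ for $q>-1$. This gives the first two claims. The inequality $n>\frac12(d+\sigma+n)$ is equivalent to $n>n_0$, so the third follows from \eqref{Sob} and the second.

\noindent\underline{Proof of (2).} Let $l:=\lfloor\frac{p+n}2\rfloor\geq n$. Applying \eqref{Hardy} $p-l$ times gives
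\begin{equation}\label{Trade}
X^p\subset H^l_{\sigma+2l-p}\subset H^l_{\sigma+n}.
\end{equation}
Thus $\nabla^ib\in H^{l-i}_{\sigma+n}$ and $\nabla^jf\in H^{n-j}_{\sigma+n}$. Since
\[
(l-i)+(n-j)\geq\tfrac{p+n-1}2-(i+j-n)>\tfrac{n_0+n}2,
\]
we may apply \eqref{Bilinear}.

\noindent\underline{Proof of (3).} The first claim is the case $s=n$, $q=\sigma+n$ of the discussion above. If $n>n_0+2$, that discussion also applies to $H^{n-1}_{\sigma+n}\supset X^{n-1}$. Estimating $\nabla\Phi(f)=\Phi'(f)\nabla f$ in this algebra gives \eqref{Tame}.

\noindent\underline{Proof of (4).} For $k\leq n$, the difference $\nabla^k(r\nabla^2f)-r\nabla^{k+2}f$ is a sum of terms $\nabla^i(\nabla r)\nabla^j(\nabla f)$ with $i+j=k$. By \eqref{Product}, it is $O(\|\nabla f\|_{X^n})$ in $L^2_{\sigma+n}$. Both inequalities follow from this and (1).

\noindent\underline{Proof of (5).} The case $n=0$ is immediate, so let $n\geq1$. By \eqref{Trade}, $\nabla\eta\in H^{l-1}_{\sigma+n}$, where $l-1\geq n-1$ and $l-1>\frac12(n_0+n)$. So $\nabla\eta$ and $(\nabla\eta)^{-1}$ multiply $H^c_{\sigma+n}$ for $c\leq n-1$. Using $\nabla(f\circ\eta)=\nabla\eta\,(\nabla f)\circ\eta$, induction on $c$ shows that $f$ and $f\circ\eta$ have comparable $H^c_{\sigma+n}$ norms for all $c\leq n$.
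\end{proof}

\end{document}
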